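\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[margin=1.1in]{geometry}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\E{\mathbb{E}}
\newcommand\PP{\mathbb{P}}
\newcommand\Nc{\mathcal{N}}
\newcommand\Bc{\mathcal{B}}
\newcommand\Rc{\mathcal{R}}
\newcommand\Pc{\mathcal{P}}
\newcommand\Uc{\mathcal{U}}
\newcommand\eps{\varepsilon}
\newcommand\weak{\rightsquigarrow}
\newcommand\nrm[1]{\|#1\|_{*}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\flux}{flux}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}
\title{Testing for Homogeneity in Location-Scale Mixtures}
\author{Claude}
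\date{Autonomous unpublished manuscript}

\begin{abstract}
The Kiefer-Wolfowitz likelihood ratio test of homogeneity is well understood for normal mixtures whose mean varies over a compact set. Gu, Koenker and Volgushev asked how it behaves when the variance is mixed as well. We answer this question for compact rectangles of means and variances. The log likelihood ratio $L_n$ diverges, and $(2L_n-c_1\log n)/\sqrt{\log n}$ is asymptotically $\Nc(c_2,2c_1)$, with constants given in closed form by complete elliptic integrals. The same law governs the test of $k$ components against the general alternative when the largest variance belongs to a single component. The parametric bootstrap remains consistent. The homogeneity test has no power against contiguous alternatives, but it is asymptotically minimax, with the sharp constant, at Hellinger distance $(\log n)^{1/4}n^{-1/2}$. We also obtain the exact asymptotic Hellinger loss of the estimator, which does not adapt to finite mixtures.
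\end{abstract}
\maketitle

\section{Introduction}

When a normal population is suspected of containing unobserved subgroups, there is seldom a reason to believe that the subgroups share a variance, let alone a known one. The natural alternative to homogeneity is then a mixture over both mean and variance. The nonparametric MLE of Kiefer and Wolfowitz (1956) is available for this model, and it is computable by the convex methods of Koenker and Mizera (2014). What has been missing is a distribution theory for the resulting likelihood ratio test (LRT).

For mixtures of the mean alone such a theory exists. Building on Gassiat (2002) and Aza\"is, Gassiat and Mercadier (2009), Gu, Koenker and Volgushev (2018) show that the LRT has a tight limit when the mean is confined to a compact interval, and that the parametric bootstrap estimates this limit consistently. They leave open both identification and the behavior of the LRT when location and scale are mixed together. The first question has recently been settled. Le, Bariletto, Rinaldo and Ho (2026) and Nguyen and Nguyen (2026) show that the mixing distribution is not identified on any parameter set with interior. The mixture density, and with it the likelihood ratio, is nevertheless well defined. Our objective is to settle the second question.

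We will show that twice the log likelihood ratio behaves like a $\chi^2$ variable with
\[
c_1\log n+c_2\sqrt{\log n}+o(\sqrt{\log n})
\]
degrees of freedom, and we compute both constants. Since the standard deviation is of order $\sqrt{\log n}$, both are needed for a limit law. This is a Wilks phenomenon with growing degrees of freedom, in the sense of Fan, Zhang and Zhang (2001), although the procedure has no bandwidth or sieve. We then prove that the bootstrap is valid, and that the LRT has the best possible worst-case local power.

Two sources of divergence of mixture likelihood ratios were known. Hartigan (1985) found that an unbounded range of means causes divergence, and Jiang and Zhang (2019) bound the nonparametric statistic between $\sqrt{\log n}$ and $\log n$ for slowly growing ranges. For compactly supported location mixtures, Zhang and Volgushev (2025) prove that the statistic is tight if the true mixing distribution is finite and diverges otherwise, at a rate that they leave open. Zhang and Volgushev (2026) show that the estimator attains the parametric rate in the finite case, while Hundrieser and Manole (2026) obtain the worst-case squared Hellinger rate $\log n/(n\log\log n)$. For location-scale mixtures Ghosal and van der Vaart (2001) bound the squared Hellinger loss by a power of $\log n$ divided by $n$, and the EM test of Chen and Li (2009) treats two-component alternatives. To our knowledge neither a limit law nor the order of the nonparametric statistic was known. Our results show that tightness and adaptation at finite mixtures both fail once the variance is mixed.

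The next section gives the limit theory and the bootstrap, and Section~\ref{sec:power} considers power. The statistical arguments are in Appendix~\ref{app:A}. They rest on two dimension bounds, which are verified in Appendix~\ref{app:B}.

\section{Likelihood Ratio Tests for Location-Scale Mixtures}

\subsection{Maximum Likelihood Estimation of General Mixtures}
Fix a rectangle $\Theta=[L,U]\times[\underline v,\overline v]$ with $\underline v>0$. For $\theta=(\mu,v)$ let $\phi_\theta$ be the $\Nc(\mu,v)$ density, and write $\phi=\phi_{(0,1)}$. For a distribution $\eta$ on $\Theta$ and observations $X_1,\dots,X_n$ put
\[
p_\eta=\int\phi_\theta\,d\eta(\theta),\qquad \ell_n(\eta)=\sum_{i=1}^n\log p_\eta(X_i).
\]
Let $\hat\eta$ be any maximizer of $\ell_n$. One exists because $\Theta$ is compact. The statistic for testing $k$ components against the general alternative is
\[
L_n^{(k)}=\ell_n(\hat\eta)-\sup\{\ell_n(\eta):\eta\text{ has at most }k\text{ atoms}\},
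\]
and $L_n=L_n^{(1)}$ is the statistic for homogeneity. We write $H^2(p,q)=\int(\sqrt p-\sqrt q)^2$.

The failure of identification is easy to describe. If $\mathsf B$ is a standard Brownian motion and $\tau\le v-\underline v$ is a stopping time, the strong Markov property gives
\begin{equation}\label{eq:stop}
\phi_{(\mu,v)}=\E\,\phi_{(\mu+\mathsf B_\tau,\,v-\tau)} .
\end{equation}
Stopping at the first exit from $\Theta$ shows that every $p_\eta$ is also a mixture over the three sides $\{\mu=L\}$, $\{\mu=U\}$ and $\{v=\underline v\}$. This representation is due to Nguyen and Nguyen (2026). All hypotheses below are accordingly statements about the density of the observations.

\subsection{Asymptotic Theory of the Likelihood Ratio}
Suppose that the data are iid with density $p_0=p_{\eta_0}$, where
\begin{enumerate}
\item[(A)] $\eta_0$ has an atom at an interior point $\theta_0=(\mu_0,v_0)$ of $\Theta$, and the rest of its mass lies in $\{v\le v_1\}$ for some $v_1<v_0$.
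\end{enumerate}
This covers homogeneity, and every finite mixture whose widest component is unique and interior. Define
\[
T=1-\frac{\underline v}{v_0},\qquad a=\frac{U-L}{\sqrt{v_0}},\qquad
K=\int_0^{\pi/2}\frac{d\vartheta}{\sqrt{1-T^2\sin^2\vartheta}},
\]
and let $K'$ be the same integral with $T^2$ replaced by $1-T^2$. The constants in our limit law are
\begin{equation}\label{eq:c}
c_1=\frac{2K}{\pi K'},\qquad
c_2=\frac{a\,\Gamma(1/4)^2}{(2\pi K')^{3/2}\sqrt T}\Big(\frac1{\sqrt{1-T}}+\frac1{\sqrt{1+T}}\Big).
\end{equation}
Our main result concerns $\Lambda_n=\ell_n(\hat\eta)-\ell_n(\eta_0)$.

\begin{theorem}\label{th:main}
Under (A),
\begin{equation}\label{eq:main}
\frac{2\Lambda_n-c_1\log n}{\sqrt{\log n}}\weak\Nc(c_2,2c_1),
\end{equation}
and $4nH^2(p_{\hat\eta},p_0)/\log n\to c_1$ in probability. The limit \eqref{eq:main} is unchanged if the sample is iid from densities $p_n$ whose $n$-fold products are contiguous to those of $p_0$.
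\end{theorem}

The limit depends on $\eta_0$ only through $v_0$, and it does not depend on $\overline v$. In particular we do not assume $\overline v<2v_0$, so the scores of the model need not be square integrable.

The proof locates the model, near $p_0$, between two linear spaces of almost the same dimension. After an affine change of the data we may assume that $\theta_0=(0,1)$, and we do so in all proofs. Then $c\phi\le p_0\le C\phi$ by (A). Write
\[
N=\log n,\qquad I_n=[-\sqrt{2N},\sqrt{2N}],\qquad h_\eta=(p_\eta-p_0)/\phi,
\]
and let $\|\cdot\|$ be the norm of $L^2(\phi)$. A quantity is called \emph{negligible} if it is $O(n^{-1/2}N^{-A})$ for every $A$.

\begin{prop}\label{prop:up}
Assume (A). There are real subspaces $W_n\subset L^2(\phi)$ with
\[
\dim W_n\le c_1N+c_2\sqrt N+O(N^{1/4}\log^4N)
\]
such that, uniformly over all $\eta$ with $nH^2(p_\eta,p_0)\le N^3$, the distance from $h_\eta1_{I_n}$ to $W_n$ is negligible. So is the norm of $\min(h_\eta,0)$ restricted to $\{1.3\sqrt N\le|x|\le\sqrt{2N}\}$.
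\end{prop}

\begin{prop}\label{prop:low}
Assume (A). For every $\eps>0$ there are $c>0$ and, for large $n$, real subspaces $V_n\subset L^2(\phi)$ with
\[
\dim V_n=\lceil c_1N+(c_2-\eps)\sqrt N\rceil
\]
such that every $h\in V_n$ with $\|h\|\le n^{-1/2}e^{c\sqrt N}$ equals $h_\eta$ for some distribution $\eta$ on $\Theta$.
\end{prop}

\begin{remark}
By \eqref{eq:stop}, a single normal density is also a mixture with a positive mixing density on an open set, so it can be perturbed in infinitely many two-sided directions. Zhang and Volgushev (2025) use such perturbations to prove divergence at infinitely supported location mixtures. The difficulty here is to count the directions that are visible at precision $n^{-1/2}$, with an error $o(\sqrt N)$.

The inner product of $\phi_{(0,1+t)}/\phi$ and $\phi_{(0,1+t')}/\phi$ is $(1-tt')^{-1/2}$, which is analytic in the unit disc. The components narrower than $\phi$ correspond to $t\in[-T,0]$. Up to normalization, $c_1$ is the capacity of the condenser formed by this segment and the unit circle. That capacities govern the widths of classes of analytic functions is classical; see Bandtlow and Nivoche (2019) for the history. Mixing the mean perturbs this potential problem by a relative amount $N^{-1/2}$, which produces $c_2$. Components wider than $\phi$ can be added but not subtracted, and they contribute $o(\sqrt N)$. \hfill$\blacksquare$
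\end{remark}

\subsection{Asymptotic Critical Values}
Let $z_\alpha=\Phi^{-1}(1-\alpha)$. Theorem~\ref{th:main} suggests rejecting when
\begin{equation}\label{eq:cv}
2L_n^{(k)}>c_1\log n+(c_2+z_\alpha\sqrt{2c_1})\sqrt{\log n},
\end{equation}
with $c_1$ and $c_2$ evaluated at the largest variance of the fitted $k$-component model.

\begin{example}
For $\underline v/v_0=3/4$, $1/2$ and $1/4$, the constant $c_1$ equals $0.363$, $0.498$ and $0.674$, and $c_2/a$ equals $0.730$, $0.831$ and $1.096$. With $a=4$ the term in $\sqrt{\log n}$ exceeds the leading term at any practical sample size. We therefore do not expect \eqref{eq:cv} to be accurate in moderate samples. \hfill$\blacksquare$
\end{example}

\subsection{A Parametric Bootstrap Method for Critical Values}
The alternative is the procedure of McLachlan (1987), which Gu, Koenker and Volgushev (2018) justified when the statistic has a tight limit.
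\begin{enumerate}
\item Fit the $k$-component model by maximum likelihood, with components in $\Theta$.
\item Draw $B$ samples of size $n$ from the fit and compute $L_n^{(k)}$ for each.
\item Reject if the observed $L_n^{(k)}$ exceeds the empirical $(1-\alpha)$-quantile $q_n$ of these values.
\end{enumerate}

\begin{theorem}\label{th:boot}
Suppose that $\eta_0$ satisfies (A) and has exactly $k$ atoms, all interior to $\Theta$. Then \eqref{eq:main} holds with $L_n^{(k)}$ in place of $\Lambda_n$. For $\alpha\in(0,1)$ and $B=B_n\to\infty$, the rejection probabilities of the bootstrap test and of \eqref{eq:cv} tend to $\alpha$, both under $p_0$ and under every contiguous sequence of iid alternatives.
\end{theorem}

For $k=1$ the theorem applies to every normal distribution with parameter in the interior of $\Theta$.

\section{Power against General Alternatives}\label{sec:power}

In location mixtures the LRT competes with the $C(\alpha)$ test at the $n^{-1/2}$ scale. Theorem~\ref{th:boot} shows that this is no longer so when the variance is mixed. We now show that the loss is the unavoidable price of guarding against the whole class. Fix an interior point $\theta_0$ and $\lambda>0$, and consider the mixtures whose moment-matched normal is $\phi_{\theta_0}$:
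\[
\mathcal A_n(\lambda)=\big\{\eta:\ p_\eta\text{ has mean }\mu_0\text{ and variance }v_0,\quad 4nH^2(p_\eta,\phi_{\theta_0})\ge\lambda\sqrt{\log n}\big\}.
\]

\begin{theorem}\label{th:power}
For $k=1$ and $B_n\to\infty$,
\[
\lim_{n\to\infty}\ \inf_{\eta\in\mathcal A_n(\lambda)}\PP_\eta(L_n>q_n)=1-\Phi\Big(z_\alpha-\frac{\lambda}{\sqrt{2c_1}}\Big).
\]
For any sequence of tests with asymptotic level at most $\alpha$ at $\phi_{\theta_0}$, the upper limit of the worst-case power over $\mathcal A_n(\lambda)$ is at most this number.
\end{theorem}

\begin{remark}
Tests built from finitely many fixed, centered, square integrable scores, as $C(\alpha)$ tests are, have trivial worst-case power. Choose $h\in V_n$ orthogonal to the scores and to $x$ and $x^2$, with $n\|h\|^2=N$. Then $\phi(1+h)$ is a mixture in $\mathcal A_n(\lambda)$ for large $n$, and $\|h\|_\infty\to0$ by \eqref{eq:supV} below. The normalized score sums thus have the same limit law as under the null, while the power of the LRT tends to one. \hfill$\blacksquare$
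\end{remark}

\section{Conclusion}

Mixing the variance changes the likelihood ratio test qualitatively. Its degrees of freedom grow like $\log n$ even on a compact parameter set, and the lower bound imposed on the variance acts as the smoothing parameter. The test can still be calibrated by the bootstrap, and no test has better worst-case local power. Our results are asymptotic, and we have not studied the finite sample accuracy of the bootstrap. They do not cover ties in the largest variance, or the smaller model with a common unknown variance.

\appendix
\section{Technical details}\label{app:A}

Throughout, $n$ is large, and $c,C$ denote positive constants that do not depend on $n$, $\theta$ or $\eta$. We use repeatedly that
\begin{equation}\label{eq:lip}
|(\log p_\eta)'(x)|\le C(1+|x|).
\end{equation}
Applying Proposition~\ref{prop:low} to $\pm h$ and using $h_\eta\ge-C$ gives
\begin{equation}\label{eq:supV}
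\int h\phi=0,\qquad \|h\|_\infty\le Cn^{1/2}e^{-c\sqrt N}\|h\|\qquad(h\in V_n).
\end{equation}
For an iid sample put $M(f)=\sum_i\{\log(1+f(X_i))-\E f(X_1)\}$.

\begin{lemma}\label{lem:quad}
Let the $X_i$ be iid with density $q$. Let $\Uc$ be a real linear space of dimension $d\to\infty$, $d=O(N)$, on which $\|f\|_\infty\le N^{-10}n^{1/2}\|f\|_{L^2(q)}$. Both $q$ and $\Uc$ may depend on $n$. For an orthonormal basis $(u_j)$ put
\[
f_\xi=n^{-1/2}\sum_j\xi_ju_j,\qquad Z_j=n^{-1/2}\sum_i\Big(u_j(X_i)-\int u_jq\Big),\qquad S(\Uc)=|Z|^2 .
\]
Then
\[
\sup_{|\xi|\le2N}\big|M(f_\xi)-\xi^\top Z+\tfrac12|\xi|^2\big|=o_P(1),\qquad \frac{S(\Uc)-d}{\sqrt{2d}}\weak\Nc(0,1).
\]
The second assertion remains true if the sample is drawn from $p_n$ with $nH^2(p_n,q)=O(1)$.
\end{lemma}

\noindent\textbf{Proof.} We have $\sum_ju_j^2\le nN^{-20}$. The expected squared Frobenius distance between the empirical Gram matrix and the identity is therefore at most $dN^{-20}$. Hence $\sum_if_\xi(X_i)^2=|\xi|^2(1+O_P(N^{-9}))$ uniformly. As $\|f_\xi\|_\infty\le2N^{-9}$, Taylor expansion gives the first assertion.

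We may choose $u_2,\dots,u_d$ centered, and $Z_1=O_P(1)$. Bentkus (2003) shows that for iid centered vectors $Y_i\in\R^d$ with identity covariance, the normal approximation to $n^{-1/2}\sum Y_i$ has error at most $Cd^{1/4}n^{-1/2}\E|Y_1|^3$ on convex sets. Here this is $O(d^{5/4}N^{-10})$, which gives the second assertion.

Finally, write $H=H(p_n,q)$. For $f\in\Uc$ of unit norm,
\[
\Big|\int f(p_n-q)\Big|\le2H+\|f\|_\infty H^2=O(n^{-1/2}),\qquad \big|\|f\|_{L^2(p_n)}-1\big|\le\|f\|_\infty H=O(N^{-10}).
\]
So under $p_n$ the vector $(Z_2,\dots,Z_d)$ has bounded mean and covariance $I+O(N^{-10})$. Standardizing it changes $S(\Uc)$ by $O_P(1)$, and the same bound applies. \hfill$\Box$

\medskip
\noindent\textbf{Proof of Theorem \ref{th:main}.} Put $f_\eta=p_\eta/p_0-1$, and let $\|\cdot\|_0$ be the norm of $L^2(p_0)$. Multiplication by $\phi/p_0$ takes $h_\eta$ to $f_\eta$ and distorts norms by bounded factors. We transfer $V_n$ and $W_n$ in this way and keep their names. By \eqref{eq:supV}, Lemma~\ref{lem:quad} applies to $V_n$, and the choice $\xi=Z$ gives
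\begin{equation}\label{eq:lower}
2\Lambda_n\ge S(V_n)-o_P(1).
\end{equation}
For the upper bound let $J=\{x:n\phi(x)\ge N^{24}\}\subset I_n$, so that
\[
\ell_n(\eta)-\ell_n(\eta_0)=M(f_\eta1_J)+M(f_\eta1_{J^c}).
\]
The statements that follow hold with probability tending to one.

\emph{The center.} Let $\Pc=\{1_J\,q/p_0:q\text{ a polynomial of degree at most }C_1N\}$, with $C_1$ large. By Taylor expansion of the exponential, each $f_\eta1_J$ is uniformly within $n^{-2}$ of an element of $\Pc$. A polynomial of degree $m$ on an interval $Y$ satisfies $\sup_Yq^2\le(m+1)^2|Y|^{-1}\int_Yq^2$. Taking $|Y|=N^{-1/2}$ gives $\|f\|_\infty^2\le CnN^{5/2-24}\|f\|_0^2$ on $\Pc$, so Lemma~\ref{lem:quad} applies to $\Pc$. Its expansion extends to all $f_\eta1_J$ with $n\|f_\eta1_J\|_0^2\le N^2$. Since $M$ is concave and the model is convex, it follows that
\begin{equation}\label{eq:center}
\sup_\eta M(f_\eta1_J)\le CN,\qquad M(f_\eta1_J)\le-N^2/4\quad\text{if }n\|f_\eta1_J\|_0^2\ge N^2 .
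\end{equation}

\emph{The tails.} No observation falls outside $I_n$, and at most $N^{24}$ fall outside $J$. As $\log(p_\eta/p_0)\le CN$ on $I_n$, we get $M(f_\eta1_{J^c})\le CN^{25}-n\int_{J^c}p_\eta$. By \eqref{eq:center}, $\hat\eta$ therefore belongs to the deterministic set $\{\eta:n\int_{J^c}p_\eta\le N^{26}\}$.

The set $Y=I_n\setminus J$ consists of two intervals of length $O(N^{-1/2}\log N)$. On each of them $\log\phi_\theta$ is a quadratic with oscillation $O(\log N)$. So for any fixed $A$, every $\phi_\theta$, and hence every $p_\eta$, agrees there with a polynomial of degree $O(\log N)$ up to relative error $N^{-A}$. Also $-CN\le\log p_\eta\le C$ on $Y$. By a volume argument, the above set of $\eta$ has a subset of cardinality $\exp(C\log^2N)$ that approximates every $\log p_\eta$ on $Y$ to within $N^{-27}$. Write $H_Y^2(\eta)=\int_Y(\sqrt{p_\eta}-\sqrt{p_0})^2$. For fixed $\eta$,
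\[
\E\exp\{\tfrac12M(f_\eta1_Y)\}\le\exp\{-\tfrac n2H^2_Y(\eta)\}.
\]
We apply a union bound over the subset. Passing from the subset to $\hat\eta$ changes $M$ and $nH_Y^2$ by $o(1)$. Outside $I_n$ we have $M(f_\eta1_{I_n^c})\le-nH^2_{I_n^c}(\eta)+2n\int_{I_n^c}p_0$, and the last term is $o(1)$. Hence
\begin{equation}\label{eq:tail}
M(f_{\hat\eta}1_{J^c})\le-nH^2_{J^c}(\hat\eta)+C\log^2N .
\end{equation}

\emph{Conclusion.} Since $\Lambda_n\ge0$, \eqref{eq:center} and \eqref{eq:tail} give $n\|f_{\hat\eta}1_J\|_0^2\le N^2$ and $nH^2(p_{\hat\eta},p_0)\le N^3$. Let $W'$ be the orthogonal projection of $W_n$ on $\Pc$, enlarged within $\Pc$ if necessary so that its dimension is $c_1N+c_2\sqrt N+o(\sqrt N)$. By Proposition~\ref{prop:up}, $f_{\hat\eta}1_J$ is within negligible distance of some $f_{\hat\xi}\in W'$. Using the expansion on $\Pc$, and writing $Z$ for the score vector of $W'$, we obtain
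\begin{equation}\label{eq:upper}
2\Lambda_n\le S(W')-|\hat\xi-Z|^2-2nH^2_{J^c}(\hat\eta)+O_P(\log^2N).
\end{equation}
By Lemma~\ref{lem:quad}, $(S(V_n)-c_1N)/\sqrt N\weak\Nc(c_2-\eps,2c_1)$ and $(S(W')-c_1N)/\sqrt N\weak\Nc(c_2,2c_1)$. As $\eps$ is arbitrary, \eqref{eq:main} follows.

Comparing \eqref{eq:lower} with \eqref{eq:upper} shows that $|\hat\xi-Z|^2$ and $nH^2_{J^c}(\hat\eta)$ are $O_P(\sqrt N)$. Since $f_{\hat\eta}\to0$ uniformly on $J$, we have $4nH_J^2(\hat\eta)=|\hat\xi|^2(1+o_P(1))=c_1N(1+o_P(1))$. This gives the Hellinger loss.

Under a contiguous sequence, \eqref{eq:lower} and \eqref{eq:upper} persist. Contiguity also implies $nH^2(p_n,p_0)=O(1)$, so the last part of Lemma~\ref{lem:quad} completes the proof. \hfill$\Box$

\medskip
\noindent\textbf{Proof of Theorem \ref{th:boot}.} Let $\vartheta$ be the parameter of the $k$-component model. This model is compact and identified up to labels. Its Fisher information at the true value $\vartheta_0$ is nonsingular, because distinct normal densities and their first parameter derivatives are linearly independent. By the classical theory (Redner and Walker, 1984), $\hat\vartheta-\vartheta_0=O_P(n^{-1/2})$ and $L_n^{(k)}=\Lambda_n-O_P(1)$. Both relations persist under contiguous sequences, so \eqref{eq:main} holds for $L_n^{(k)}$ under all of these.

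Every sequence $\vartheta_n=\vartheta_0+O(n^{-1/2})$ is contiguous. The distribution function of the standardized statistic thus converges to the normal limit uniformly over $|\vartheta-\vartheta_0|\le Cn^{-1/2}$, for each $C$. By the Dvoretzky-Kiefer-Wolfowitz inequality, the empirical distribution function of the replicates is within $O_P(B^{-1/2})$ of their conditional distribution function. Therefore
\begin{equation}\label{eq:q}
(2q_n-c_1N)/\sqrt N\to c_2+z_\alpha\sqrt{2c_1}\quad\text{in probability}
\end{equation}
under any law of the data for which $\hat\vartheta-\vartheta_0=O_P(n^{-1/2})$. Half the right side of \eqref{eq:cv} has the same property, because $c_1$ and $c_2$ are smooth in $v_0$. \hfill$\Box$

\medskip
\noindent\textbf{Proof of Theorem \ref{th:power}.} Here $p_0=\phi$.

\emph{Power of the LRT.} Take any $\eta_n\in\mathcal A_n(\lambda)$, and write $r=p_{\eta_n}/\phi$ and $H=H(p_{\eta_n},\phi)$. Probabilities now refer to $p_{\eta_n}$. The first two moments are those of $\phi$ and the fourth is bounded. Hence $\hat\vartheta-\vartheta_0=O_P(n^{-1/2})$, $L_n=\Lambda_n-O_P(1)$, and \eqref{eq:q} holds. If $nH^2>N^2$, then $\E r^{-1/2}=1-H^2/2$ shows that $\Lambda_n\ge nH^2/2$ with probability at least $1-e^{-nH^2/4}$, and the power tends to one. So assume $nH^2\le N^2$.

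Let $\delta=N^{-3}$ and $\tilde r=(1-\delta)r+\delta$. For $h\in V_n$ with $n\|h\|^2\le4N^2$, the function
\[
\phi(\tilde r+h)=(1-\delta)p_{\eta_n}+\delta\phi(1+h/\delta)
\]
is a density in the model. Treating the cases $r\in[1/4,4]$ and $r\notin[1/4,4]$ separately gives
\[
\big|\|h/\tilde r\|_{L^2(p_{\eta_n})}-\|h\|\big|\le C\delta^{-1}\|h\|_\infty H,\qquad
\Big|\E\frac h{\tilde r}\Big|=\delta\Big|\int\frac{h(r-1)}{\tilde r}\phi\Big|\le C\delta\|h\|H+C\|h\|_\infty H^2 .
\]
By \eqref{eq:supV}, Lemma~\ref{lem:quad} applies to $\Uc=V_n/\tilde r$ under $p_{\eta_n}$, and $n\E(h/\tilde r)\to0$ uniformly. Since $\log\tilde r\ge(1-\delta)\log r$,
\begin{equation}\label{eq:alt}
2\Lambda_n\ge2(1-\delta)\sum_i\log r(X_i)+S(\Uc)-o_P(1).
\end{equation}

Fix $\beta\in(0,1/2)$. The set $\{r<1-\beta\}$ does not meet $\{|x|\le1.3\sqrt N\}$, since otherwise \eqref{eq:lip} would give $H^2\ge n^{-0.9}$. By the last assertion of Proposition~\ref{prop:up}, this set therefore has $\phi$-measure $o(1/n)$. So $H_1^2=\int_{r\ge1-\beta}(\sqrt r-1)^2\phi$ satisfies $nH_1^2=nH^2-o(1)$.

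The function $(1-\beta)r+\beta-r^{1-\beta}$ is nonnegative. Comparing second derivatives shows that it is at least $2\beta(1-\beta)^{3/2}(\sqrt r-1)^2$ for $r\ge1-\beta$. Thus $\E r^{-\beta}\le1-2\beta(1-\beta)^{3/2}H_1^2$. By Markov's inequality, $\sum_i\log r(X_i)\ge2(1-\beta)^2nH_1^2$ with probability tending to one. Insert this in \eqref{eq:alt}, use \eqref{eq:q}, and let $\beta$ and $\eps$ tend to zero. The lower limit of the power is at least $1-\Phi(z_\alpha-\lambda/\sqrt{2c_1})$.

\emph{Power of any test.} We use a Gaussian prior, as in Ingster and Suslina (2003). Let $\Uc$ be the subspace of $V_n$ orthogonal to $x$ and $x^2$, with dimension $d\sim c_1N$. Fix $\lambda'>\lambda$ and put $\gamma=\lambda'\sqrt N/d$. Draw $\xi\sim\Nc(0,\gamma I)$, conditioned on the shell $(\lambda+\lambda')/2\le|\xi|^2/\sqrt N\le2\lambda'$, whose probability tends to one. Then $\phi(1+f_\xi)$ is a mixture in $\mathcal A_n(\lambda)$.

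By Lemma~\ref{lem:quad}, under the null the prior average of the likelihood ratio is
\[
(1+o_P(1))\,(1+\gamma)^{-d/2}\exp\Big\{\frac{\gamma S(\Uc)}{2(1+\gamma)}\Big\}
\]
times the mass given to the shell by $\Nc(\gamma Z/(1+\gamma),\gamma I/(1+\gamma))$. This mass tends to one in probability. The logarithm of the average is thus $\gamma(S(\Uc)-d)/2-\gamma^2d/4+o_P(1)$, which converges in law to $\Nc(-s^2/2,s^2)$ with $s=\lambda'/\sqrt{2c_1}$. By the Neyman-Pearson lemma and Le Cam's third lemma, the average power is at most $1-\Phi(z_\alpha-s)+o(1)$. Let $\lambda'\downarrow\lambda$. \hfill$\Box$

\section{Verification of the Dimension Bounds}\label{app:B}

We now have $\Theta=[-a_-,a_+]\times[1-T,\overline v]$ with $a_\pm>0$ and $a_++a_-=a$. Write $t=v-1$, and $s=z^2/2$ for $z\in\C$. A function is called \emph{symmetric} if $F(\bar z)=\overline{F(z)}$.

\subsection{Preliminaries}
Let $k_z(x)=\exp(\sqrt Nzx-Ns)$, so that $\|k_z\|=e^{N|z|^2/2}$. The transform $\Bc h(z)=\int hk_z\phi$ of Bargmann (1961) maps $L^2(\phi)$ isometrically onto the entire functions in $L^2(\pi^{-1}Ne^{-N|z|^2}dA)$. Real functions correspond to symmetric ones. It is inverted by
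\[
\Rc F=\frac N\pi\int F(z)\,k_{\bar z}\,e^{-N|z|^2}dA,\qquad
\|\Rc F\|\le\nrm F:=\frac N\pi\int|F|e^{-N|z|^2/2}dA .
\]
We will also apply $\Rc$ to functions that are not holomorphic. For $t<1$ the transform of $\phi_\theta/\phi$ is $e_\theta(z)=\exp(\sqrt N\mu z+Nts)$. Put
\[
\psi=|s|-\tfrac12,\qquad\psi_0=T\max(-\re s,0),\qquad b=\max(a_+\re z,-a_-\re z).
\]
Then $|\Bc h|\le e^{N/2}\|h\|e^{N\psi}$, while $|e_\theta|\le\exp(N\psi_0+\sqrt Nb)$ if $t\le0$.

As in weighted potential theory (Saff and Totik, 1997), the dimension will be the Riesz mass of a subharmonic function lying below both weights. Here that function is explicit. Let $\kappa=1/(2K')$ and
\[
\sigma(t)=\kappa\{t(t+T)(1+Tt)\}^{-1/2},\qquad|t|\le1,\quad t\notin[-T,0],
\]
with the branch that is positive on $(0,1]$. Let $s_0$ be the minimum of $|\sigma|$ on the slit $[-T,0]$, and define
\[
D=\Big\{z:|s|\le\frac{\kappa}{|1+Te^{i\arg s}|}\Big\},\qquad E=\{z:\re s=0,\ |s|\ge s_0\},\qquad\Omega=\C\setminus(D\cup E).
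\]
Thus $D$ is a star-shaped compact set with analytic boundary, and $E$ consists of four diagonal rays. Put $z_1=\sqrt{2\sigma(1)}$ and $\flux(u)=(2\pi)^{-1}\int_{\partial D}\partial_nu$, with the normal pointing out of $D$.

\begin{lemma}\label{lem:P}
The sets $D$ and $E$ are disjoint, and $|\re z|\le z_1\le\pi^{-1/2}$ on $D$. The map $\sigma$ has a conformal inverse $t(s)$, defined for $z\in\Omega$. There is an even, symmetric, subharmonic function $P$ on $\C$, with $|\nabla P|\le|z|$, such that:
\begin{enumerate}[(i)]
\item $P=\psi$ on $D$, $\psi-P\ge c\dist(z,D)^2$, and $\flux(P)=c_1$;
\item in $\Omega$, $dP=\re(t(s)\,ds)$, so $P$ is harmonic, and $P$ is strictly increasing in $|\im s|$;
\item $P=0$ on $E$, $P<\psi_0$ off $E$, and $P-\psi_0\to0$ at infinity;
\item on $E$, $\Delta P$ has a linear density that is bounded below away from the four tips.
\end{enumerate}
\end{lemma}

\noindent\textbf{Proof.} On the unit circle $1/\sigma(t)=t|1+Tt|/\kappa$, which traces a star-shaped curve once. The slit is mapped by $1/\sigma$ to an imaginary segment of half-length $1/s_0\le T/(2\kappa)$, which lies inside that curve. By the argument principle, $1/\sigma$ maps the slit disc conformally onto the region between the curve and the segment. This gives $D\cap E=\emptyset$ and the inverse $t(s)$. Since $\sigma$ is real and decreasing on $(0,1)$, $\im t$ and $\im s$ have opposite signs.

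With $\vartheta=\arg s$ we have $|1+Te^{i\vartheta}|\ge(1+T)|\cos(\vartheta/2)|$. So on $D$,
\[
(\re z)^2=2|s|\cos^2(\vartheta/2)\le\frac{2\kappa}{1+T}=z_1^2 .
\]
Gauss's formula $K'=\pi/(2\,\mathrm{AGM}(1,T))\ge\pi/(1+T)$ gives $z_1^2\le1/\pi$.

Let $g(t)=2\re\int_0^t\sigma$. The form $\sigma\,dt$ is imaginary along the slit and along the circle, and $\int_0^1\{u(u+T)(1+Tu)\}^{-1/2}du=K'$. Hence $g$ is single valued, and it equals $0$ on the slit and $1$ on the circle. Define
\[
P=\re(s\,t(s))-\tfrac12g(t(s))\quad\text{on }\Omega,\qquad P=\psi\quad\text{on }D,\qquad P=0\quad\text{on }E.
\]
Then $P$ is continuous and (ii) holds. On $\partial D$ we have $st=|s|$, so $P$ is $C^1$ across $\partial D$. In $\Omega$ the derivative of $\psi-P$ in $|s|$ is at least $1-|t|\ge c\min(1,\dist(z,D))$. Also $\flux(P)=\mathrm{area}(D)/\pi=4\kappa K/\pi=c_1$. This proves (i).

At a point of $E$ other than a tip, $t(s)$ has two boundary values, the two points of the slit where $|\sigma|=|s|$. The larger one belongs to the side $\re s>0$. Their difference is the jump of $\partial P/\partial\re s$, which gives subharmonicity and (iv).

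As $s\to\infty$ we have $t=\kappa^2/(Ts^2)+O(s^{-4})$ for $\re s>0$, and $t=-T+O(s^{-2})$ for $\re s<0$. Hence $P-\psi_0\to0$. Along $\re s=0$, $P$ increases strictly to $0$ at the tips. The maximum principle in the two half-planes of $s$ now gives (iii). \hfill$\Box$

\medskip
For a symmetric, continuous, compactly supported $\beta\ge0$ on $E$, let $Q_\beta\ge0$ be the bounded harmonic function on $\Omega$ that equals $0$ on $\partial D$ and $\beta$ on $E$. It tends to zero at infinity.

We also need the solution $Q\ge0$ with $\beta=b$. Let $b^*\ge b$ be linear on each of the four sectors between the diagonals and equal to $b$ on the diagonals. Cut $b^*$ off near $D$ and the tips, and add the bounded solution of the remaining Dirichlet problem, whose data have compact support. This gives $Q$ with $Q-b^*$ bounded. By reflection across the rays, in each sector both $Q-b^*$ and $P-\psi_0$ are real parts of functions that are holomorphic in $1/s$ and vanish at infinity. Moreover,
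\begin{equation}\label{eq:Qodd}
Q(z)-Q(-z)\le a_+\re z\qquad(\re z\ge0).
\end{equation}
Indeed $Q(z)-Q(-\bar z)-a_+\re z$ is harmonic and bounded above on the right half of $\Omega$, and it is nonpositive on the boundary.

Green's formula with the harmonic function $\tilde g(z)=g(t(s))=O(|z|^{-2})$ gives
\begin{equation}\label{eq:flux}
\flux(Q_\beta)=\frac1{2\pi}\int_E\beta\,|\nabla\tilde g|\,|dz|,
\end{equation}
the integral being taken over both sides of each ray. Each ray corresponds to one side of the slit. There $|\nabla g|=2|\sigma|$ and $|\re z|=|\sigma|^{1/2}$. Hence
\[
\flux(Q)=\frac{2a\kappa^{3/2}}\pi\int_0^T\frac{du}{\{u(T-u)(1-Tu)\}^{3/4}}
=\frac{2a\kappa^{3/2}}{\pi\sqrt T}B(\tfrac14,\tfrac14)\,{}_2F_1(\tfrac14,\tfrac34;\tfrac12;T^2)=c_2,
\]
by Euler's integral and the identity ${}_2F_1(\frac14,\frac34;\frac12;T^2)=\frac12\{(1-T)^{-1/2}+(1+T)^{-1/2}\}$.

Since $\partial D$ is analytic, $Q$, $Q_\beta$ and $P|_\Omega$ continue harmonically to a collar inside $D$. We write $\tilde P$ for the continuation of $P|_\Omega$. The function $\psi-\tilde P$ vanishes on $\partial D$ with its gradient and has Laplacian $2$. So $\psi-\tilde P\ge c\dist(z,\partial D)^2$ in a narrow collar.

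\begin{lemma}\label{lem:dbar}
Let $u$ be symmetric and subharmonic on $\C$, with $|\nabla u|\le CN(1+|z|)$. Let $f$ be smooth, symmetric and supported in $\{|z|\le C\}$, with $|f|\le e^u$. Then $\bar\partial\gamma=f$ has a smooth symmetric solution with $|\gamma|\le C'N(1+|z|)^3e^u$.
\end{lemma}

\noindent\textbf{Proof.} Theorem 4.4.2 of H\"ormander (1990) gives a solution with
\[
\int|\gamma|^2e^{-2u}(1+|z|^2)^{-2}dA\le\int|f|^2e^{-2u}dA .
\]
Average it with $\overline{\gamma(\bar z)}$. On the disc of radius $\rho=1/(N(1+|z|))$ about $z$, the function $u$ varies by $O(1)$. The Cauchy-Pompeiu formula on this disc gives $|\gamma(z)|\le C(\rho^{-1}\|\gamma\|_{L^2}+\rho\sup|f|)$, and the bound follows. \hfill$\Box$

\subsection{Proof of Proposition \ref{prop:up}}
Put $\delta=N^{-1/2}\log N$, and let $D^\delta$ be the $\delta$-neighborhood of $D$.

\medskip
\noindent\textbf{Step 1: the main space.} Choose $\alpha\in[3,4)$ so that $d=c_1N+c_2\sqrt N+\alpha$ is an integer. On $\Omega$ and the collar there is then a symmetric holomorphic function $G_0$, positive on the positive axis, with
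\[
\log|G_0|=N\tilde P+\sqrt NQ+\alpha\log|z| .
\]
It winds $d$ times along $\partial D$. Let $\chi$ be a symmetric cutoff that equals $1$ on $\Omega$ and near $\partial D$, and $0$ on the part of $D$ inside the collar. Then $|G_0\bar\partial\chi|\le e^{NP-cN}$. Lemma~\ref{lem:dbar} with $u=NP$ yields a symmetric function $G=\chi G_0-\gamma$, holomorphic on $\C\setminus E$, with
\begin{equation}\label{eq:G}
G=G_0(1+O(e^{-cN}))\ \text{ on }\overline\Omega,\qquad|G|\le C\exp\{N\psi-cN\dist(z,D)^2\}\ \text{ on }\C\setminus E.
\end{equation}
For the second bound we used $|Q|\le C\dist(z,\partial D)$. In particular $G$ has exactly $d$ zeros, all in $D$, and $|G|\ge ce^{N\psi}$ on $\partial D$.

For symmetric entire $F$, let $w_F$ be $G$ times the sum of the principal parts of $F/G$. These functions lie in a real space $W^0$ of dimension $d$.

Call $G(z)\int(\xi-z)^{-1}d\nu(\xi)$ a \emph{Cauchy term} if $\nu$ has total variation at most $N^C$. By \eqref{eq:G} and the local integrability of the kernel, a Cauchy term has $\nrm\cdot\le N^Cn^{-1/2}$, and its restriction to the complement of $D^\delta$ has negligible norm. The residue theorem on $D$ shows that
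\begin{equation}\label{eq:w}
|F|\le N^Ce^{N\psi}\quad\Longrightarrow\quad w_F=F1_D+\text{a Cauchy term}.
\end{equation}

\medskip
\noindent\textbf{Step 2: a single component.} Consider $\theta\in\Theta$ with either $t\le0$, or $0<t<1$ and $\mu\in\{-a_-,a_+\}$. Let $t_0=C_*N^{-2}$, with $C_*$ a large constant. For $t\le0$ let $B_\theta=\emptyset$. For $t>0$ let
\[
B_\theta=\{z:\re s>\sigma(\max(t,t_0))\}.
\]
This set is bounded by two branches of a hyperbola, with vertices $\pm z_\theta$, where $z_\theta>z_1$. It does not meet $D$.

On $O_\theta=\C\setminus(E\cup\overline{B_\theta})$ we have $e_\theta/G=O(|z|^{-3})$ at infinity, for fixed $n$ and $\theta$. This follows from Lemma~\ref{lem:P}(iii) and $Q\ge b-C$. Let $d\nu_\theta=e_\theta\,d\xi/(2\pi iG)$ on the oriented boundary of $O_\theta$, which includes both sides of $E$. The residue theorem gives
\begin{equation}\label{eq:one}
e_\theta-w_{e_\theta}=e_\theta1_{B_\theta}+G\int\frac{d\nu_\theta(\xi)}{\xi-z},\qquad\nu_\theta(\C)=\frac1{2\pi i}\oint_{\partial D}\frac{e_\theta}G\,d\xi .
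\end{equation}
Put $m_\theta=1+|\nu_\theta|(\C)$. We claim that $m_\theta\le C$ for $t\le0$, and that
\begin{equation}\label{eq:pos}
m_\theta\le C+C'\re\nu_\theta(\C),\qquad|e_\theta(\pm z_\theta)|\le N^Cm_\theta|G(\pm z_\theta)|,
\end{equation}
the second bound being for $t>0$, with the sign of $\mu$. The first bound says that there is essentially no cancellation in $\nu_\theta$. It will let us exploit the positivity of $\eta$.

On $E$ we have $|e_\theta/G|\le C|z|^{-3}$. The same holds on $\partial B_\theta$ for $0<t\le t_0$, because there $Nt\re s$, $N|P|$ and $\sqrt N|Q-b|$ are all $O(N/\sigma(t_0))=O(1)$. This proves the claim for $t\le t_0$.

Now let $t>t_0$ and, by symmetry, $\mu=a_+$. By \eqref{eq:Qodd}, $|e_\theta/G|$ at a point of the left branch is at most $Ce^{-c\sqrt N}$ times its value at the opposite point. On the right branch,
\[
G_0=z^\alpha\exp\{N\mathsf p(s)+\sqrt N(a_+z+\mathsf q(s))\}.
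\]
Here $\mathsf p$ and $\mathsf q$ are holomorphic near $\{\re s\ge\sigma(1)\}\cup\{\infty\}$, real on the real axis and zero at infinity, and $\mathsf p'=t(s)$. Write $\sigma=\sigma(t)$, $s=\sigma(1+iy)$ and $\lambda=N/\sigma$. Then $c\sqrt{C_*}\le\lambda\le CN$. With $G_0$ in place of $G$, the right branch contributes
\begin{equation}\label{eq:lap}
\frac{z_\theta\,e_\theta(z_\theta)}{4\pi G_0(z_\theta)}\int_\R(1+iy)^{-(\alpha+1)/2}\exp\{-\lambda\Psi(y)-\lambda N^{-1/2}\Xi(y)\}\,dy,
\end{equation}
where $\Psi=\sigma\{\mathsf p(s)-\mathsf p(\sigma)-iy\sigma t\}$ and $\Xi=\sigma\{\mathsf q(s)-\mathsf q(\sigma)\}$.

These functions extend analytically to $1/\sigma=0$, where $\re\Psi=(\kappa^2/T)y^2/(1+y^2)$. By Lemma~\ref{lem:P}(ii), $\re\Psi>0$ for $0<|y|\le\infty$. Also $\Psi'(0)=0$ and $\Psi''(0)=-\sigma^3t'(\sigma)>0$. By compactness in $1/\sigma$ we have, uniformly in $t$,
\[
\re\Psi\ge c\min(y^2,1),\qquad|\re\Xi|\le C\min(y^2,1),
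\]
and near zero $\Psi=A_1y^2/2+O(|y|^3)$ and $\Xi=iA_2y+O(y^2)$, with $A_1\in[c,C]$ and $A_2$ real and bounded. Substitute $y=u/\sqrt\lambda$ and use dominated convergence. The integral in \eqref{eq:lap} equals
\[
\lambda^{-1/2}\Big\{\sqrt{2\pi/A_1}\,\exp\Big(-\frac{\lambda A_2^2}{2NA_1}\Big)+o(1)\Big\}\qquad\text{as }\lambda\to\infty,
\]
and the integral of the modulus is at most $C\lambda^{-1/2}$. Since $\lambda/N$ is bounded, both are of exact order $\lambda^{-1/2}$ when $C_*$ is large. Together with \eqref{eq:G} this proves \eqref{eq:pos}.

\medskip
\noindent\textbf{Step 3: the mass of wide components.} Let $nH^2(p_\eta,p_0)\le N^3$. By \eqref{eq:stop} we may assume that $\eta$ is carried by the three sides. By \eqref{eq:lip}, $p_\eta$ and $\phi$ vary by bounded factors on intervals of length $N^{-1/2}$ in $I_n$, and $\phi\ge c/n$ there. Hence $p_\eta\le N^C\phi$ on $I_n$, and so $\|h_\eta1_{I_n}\|\le N^Cn^{-1/2}$.

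Let $\rho_\theta=\phi_\theta/\sqrt\phi$ and $x_n=\sqrt{2N}$. The function $\log\rho_\theta$ is quadratic with second derivative $(t-1)/(2v)$. For $t<1$ it peaks at $x_\theta=2\mu/(1-t)$. We divide the components into three classes:
\begin{enumerate}
\item[III:] $t\ge1$, or $0<t<1$ and $|x_\theta|>x_n$;
\item[II:] $0<t<1$ and $2\sqrt N(z_1+\delta)\le|x_\theta|\le x_n$;
\item[I:] all others.
\end{enumerate}
We have
\begin{equation}\label{eq:end}
\int\{\rho_\theta(x_n)+\rho_\theta(-x_n)\}\,d\eta\le N^Cn^{-1/2}.
\end{equation}
In class III, the maximum of $\rho_\theta$ on $I_n$ is attained at an endpoint. In classes I and II, the peak lies in $I_n$ and $1-t\ge cN^{-1/2}$. So the $L^2(dx)$ norm of $\rho_\theta$ outside $I_n$ is at most $N^C\{\rho_\theta(x_n)+\rho_\theta(-x_n)\}$.

Let $\eta'$ be the restriction of $\eta$ to classes I and II. It follows from \eqref{eq:end} that $h'=\int(\phi_\theta/\phi)\,d(\eta'-\eta_0)$ has norm at most $N^Cn^{-1/2}$. Thus $F'=\Bc h'$ satisfies $|F'|\le N^Ce^{N\psi}$, and $|\oint_{\partial D}F'/G|\le N^C$. Now integrate \eqref{eq:pos} and \eqref{eq:one}, recalling that $\eta_0$ is carried by $\{t\le0\}$. We obtain
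\begin{equation}\label{eq:mass}
\int m_\theta\,d\eta'\le N^C,\qquad F'-w_{F'}=\int e_\theta1_{B_\theta}\,d\eta'+\text{a Cauchy term}.
\end{equation}

For $z=x+iy$,
\begin{equation}\label{eq:bump}
|e_\theta(z)|e^{-N|z|^2/2}=\exp\{\sqrt N\mu x-\tfrac12N(1-t)x^2-\tfrac12N(1+t)y^2\}.
\end{equation}
This peaks at $x_\theta/(2\sqrt N)$, with value $\exp\{\mu^2/(2(1-t))\}$, which is comparable to $\sup\rho_\theta$. On the strip $\{|x|\le1,\ |y|\le N^{-2}\}$ we have $\re e_\theta\ge|e_\theta|/2$. In class II, $z_\theta=z_1+O(N^{-1/2})$, so the part of the strip within $1/N$ of the peak lies in $B_\theta$. By \eqref{eq:w} and \eqref{eq:mass}, the restriction of $\int e_\theta1_{B_\theta}d\eta'$ to the strip has $\nrm\cdot\le N^Cn^{-1/2}$. Taking real parts, and using \eqref{eq:end} for class III, we conclude that
\begin{equation}\label{eq:wide}
\int_{\mathrm{II}\cup\mathrm{III}}\ \sup_{I_n}\rho_\theta\ d\eta\le N^Cn^{-1/2}.
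\end{equation}

\medskip
\noindent\textbf{Step 4: approximating the wide components.} In classes II and III, $q=\log\rho_\theta$ satisfies $q''\ge-CN^{-1/2}$, and $|q'|\le C\sqrt N$ on $I_n$. Partition $I_n$ into two end intervals of length $N^{-1/2}$ and $O(N^{1/4})$ further intervals, each of length at most $N^{1/4}$ and with its concentric triple inside $I_n$.

Let $q^*=\max_{I_n}q$. On an end interval $q$ has bounded oscillation. On any other interval, let $x_0$ maximize $q$. If $q(x_0)<q^*-\log^2N$, we replace $\rho_\theta$ by zero there. Otherwise, for $x$ in the interval,
\[
q(x)=2q(x_0)-q(2x_0-x)+q''(x-x_0)^2\ge q^*-2\log^2N-C .
\]
Taylor expansion of the exponential thus approximates $\rho_\theta$ on $I_n$ by a piecewise polynomial of degree $O(\log^2N)$, with error $O(e^{q^*-\log^2N})$. By \eqref{eq:wide}, the contribution of classes II and III to $h_\eta1_{I_n}$ is within negligible distance of a fixed space of dimension $O(N^{1/4}\log^2N)$.

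\medskip
\noindent\textbf{Step 5: approximating the rest.} Let $h''=\int_{\mathrm I}(\phi_\theta/\phi)\,d\eta-p_0/\phi$ and $F=\Bc h''$. By \eqref{eq:wide}, $\|h''\|\le N^Cn^{-1/2}$. As in \eqref{eq:mass},
\[
R:=F-w_F=\int_{\mathrm I}e_\theta1_{B_\theta}\,d\eta+\text{a Cauchy term},
\]
where the measure in the Cauchy term is carried by $E\cup B^*$, with $B^*=\{\re z^2\ge z_1^2\}$.

Let $\theta$ be in class I with $t>0$. Then $1-t\ge cN^{-1/2}$, and the peak of \eqref{eq:bump} has modulus at most $z_1+\delta$. So on $B_\theta$ the expression \eqref{eq:bump} is at most $C\exp\{-c\sqrt N(|x|-z_\theta)^2-Ny^2/2\}$ times its value at the vertex on the side of $\mu$. By \eqref{eq:pos} and \eqref{eq:G}, that value is at most $N^Cm_\theta n^{-1/2}e^{-cN(z_\theta-z_1)^2}$. Together with \eqref{eq:mass}, this shows that $\nrm R\le N^Cn^{-1/2}$, and that $R$ has negligible norm outside $D^\delta\cup\Sigma$, where
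\[
\Sigma=\{\,||x|-z_1|\le N^{1/4}\delta,\ |y|\le\delta\,\}.
\]

We cover $D^\delta\cup\Sigma$ by two kinds of discs. Since $|x|\le z_1+\delta$ on $D^\delta$, the points of $D^\delta$ within distance $r\ge\delta$ of $B^*$ lie in two rectangles with sides $O(r)$ and $O(\sqrt r)$. Those at distance between $r$ and $2r$ are therefore covered by $O(r^{-1/2})$ discs of radius $cr$ whose triples avoid $E\cup B^*$. Summing over dyadic $r\ge\delta$ gives $O(N^{1/4})$ discs. On the double of each, $R/G$ is holomorphic and bounded by $N^C$.

The remaining points of $D^\delta$, together with $\Sigma$, are covered by $O(N^{1/4}\log^2N)$ discs of radius $N^{-1/2}$. Near the center $z'$ of such a disc, $R(z)\exp(-N\bar z'z+N|z'|^2/2)$ is holomorphic with modulus comparable to $|R|e^{-N|z|^2/2}$. By the mean value property it is bounded by $N^Cn^{-1/2}$ on the doubled disc.

On each disc of either kind, replace the bounded holomorphic factor by its Taylor polynomial of degree $\lceil\log^2N\rceil$. Using a partition subordinate to the cover, we find that $R$ is within negligible $\nrm\cdot$-distance of a fixed space of dimension $O(N^{1/4}\log^4N)$. Apply $\Rc$ to this space and take real and imaginary parts. Add $\Rc W^0$ and the space of Step 4, and restrict to $I_n$. Since $h''=\Rc w_F+\Rc R$, the result is the required space $W_n$.

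For the last assertion note that $h_\eta\ge h''$. By \eqref{eq:w}, the above bounds on $R$, and $z_1\le\pi^{-1/2}$, the function $F$ has $\nrm F\le N^Cn^{-1/2}$ and negligible norm outside $\{|\re z|\le0.6\}$. Also $|k_{\bar z}(x)|^2\phi(x)e^{-N|z|^2}=\phi(x-2\sqrt N\re z)$. Hence $h''=\Rc F$ has negligible norm on $\{|x|\ge1.3\sqrt N\}$. \hfill$\Box$

\subsection{Proof of Proposition \ref{prop:low}}
Here we treat $N$ as a free large parameter, and constants may depend on $\eps$. We will construct a real space of dimension at least $c_1N+(c_2-2\eps)\sqrt N$ in which every $h$ with $\|h\|\le e^{-N/2-7\eps\sqrt N}$ is of the form $h_\eta$. The proposition follows by taking $N=\log n-16\eps\sqrt{\log n}$, renaming $\eps$, and passing to a subspace.

\medskip
\noindent\textbf{Step 1: a subharmonic weight.} Choose $a'_\pm\in(0,a_\pm)$, and let $b'$ be the corresponding version of $b$. By \eqref{eq:flux} we can choose them, together with a compactly supported $\beta\le b'$, so that $\flux(Q_\beta)\ge c_2-\eps$. Let
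\[
Q'(z)=\int Q_\beta(z/y)\,\omega(y)\,dy,
\]
where $\omega$ is a smooth probability density on $[1+\delta,1+2\delta]$. We take $\delta$ fixed and so small that $|Q'-Q_\beta|\le\eps$ on $\overline\Omega$.

Then $\flux(Q')=\flux(Q_\beta)$, and $Q'$ is harmonic outside $D$ and in a narrower collar, except on $E'=(1+\delta)E$. In polar coordinates $(r,\vartheta)$, the functions $r\partial_rQ'$ and $(r\partial_r)^2Q'$ are bounded because $\omega$ is smooth. By harmonicity so is $\partial_\vartheta^2Q'$ off $E'$. Hence $Q'$ is Lipschitz, and $\Delta Q'$ has a bounded linear density on $E'$. By Lemma~\ref{lem:P}(iv), $NP+\sqrt NQ'$ is subharmonic outside $D$ for large $N$.

Let $u$ be this function outside $D$. In the collar let $u=\max(N\tilde P+\sqrt NQ',\,N\psi-c'N)$, and further inside let $u=N\psi-c'N$. For small $c'>0$ this defines a subharmonic function that satisfies the hypotheses of Lemma~\ref{lem:dbar}. It is harmonic in a fixed annular neighborhood $A$ of $\partial D$, and
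\[
u\ge N\psi-\eps\sqrt N\quad\text{on }\partial D,\qquad\flux(u)\ge c_1N+(c_2-\eps)\sqrt N .
\]

\medskip
\noindent\textbf{Step 2: an entire function with this weight.} Let $\chi$ be a radial cutoff at scale $1/N$ that equals $1$ near the point $z_1\in\partial D$. Solve $\bar\partial\gamma=e^{u(z_1)}\bar\partial\chi/(z-z_1)$ by Lemma~\ref{lem:dbar}. Then $G_1=e^{u(z_1)}\chi-(z-z_1)\gamma$ is entire and symmetric, with $G_1(z_1)=e^{u(z_1)}$ and $|G_1|\le N^C(1+|z|)^4e^u$.

On $A$, the function $u+C\log N-\log|G_1|$ is nonnegative and superharmonic, and it is $O(\log N)$ at $z_1$. It dominates the sum of the Green functions of $A$ with poles at the zeros of $G_1$. So a smaller symmetric annulus $A'\Subset A$ around $\partial D$ contains only $O(\log N)$ zeros $z_j$.

Put $G=G_1/\prod_j(z-z_j)$. On $A$, each $-\log|z-z_j|$ is at most a constant plus the corresponding Green function, and off $A$ it is at most a constant. Therefore, with a larger $C$,
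\[
|G|\le N^C(1+|z|)^4e^u\quad\text{on }\C,\qquad|G(z_1)|\ge N^{-C}e^{u(z_1)} .
\]
By Harnack's inequality on $A'$, the harmonic function $\log|G|-u$ and its gradient are $O(\log N)$ on $\partial D$. Hence $G$ has $d=\flux(u)+O(\log N)$ zeros in $D$. Let $q_0$ be the real monic polynomial with these zeros.

\medskip
\noindent\textbf{Step 3: the space.} Consider the functions $F=Gq/q_0$, where $q$ is a real polynomial of degree at most $d-8$ and $F(0)=0$. They form a space of the required dimension. Each is entire, and since $\psi_0\le T|z|^2/2$, it equals $\Bc h$ for a real $h$ with $\int h\phi=0$.

Suppose that $\|h\|\le e^{-N/2}$. Then $|F|\le e^{N\psi}$, so $|F/G|\le N^Ce^{\eps\sqrt N}$ on $\partial D$. The maximum principle, applied to $z^8F/G$ outside $D$, gives
\[
|F|\le N^C(1+|z|)^{-4}\exp\{NP+\sqrt N(Q_\beta+2\eps)\}\qquad\text{on }\overline\Omega .
\]
The set $D\cup\{Q_\beta\ge b'+\eps\}$ is compact and disjoint from $E$, so $P\le\psi_0-c$ on it. For fixed $\rho>0$ the same holds on the part of $D\cup\{Q_\beta\ge\eps\}$ where $\re z^2\ge\rho^2$. Thus for large $N$,
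\begin{align}
|F|&\le(1+|z|)^{-4}\exp\{N\psi_0+\sqrt Nb'+4\eps\sqrt N\}&&\text{on }\C,\label{eq:F1}\\
|F|&\le(1+|z|)^{-4}\exp\{4\eps\sqrt N\}&&\text{on }\{\re z^2\ge\rho^2\}.\label{eq:F2}
\end{align}
We fix $\rho=\eps/a$.

\medskip
\noindent\textbf{Step 4: representation as a mixture.} Write $\hat F(\zeta)=F(\zeta/\sqrt N)$. The two-sided Laplace transform of $h\phi$ is $\hat F(\zeta)e^{\zeta^2/2}$. By \eqref{eq:F1} and Fourier inversion, $h\phi=\phi_{(0,1-T)}*g$, where
\[
g(x)=\frac1{2\pi i}\int_{i\R}\hat F(\zeta)e^{T\zeta^2/2-x\zeta}d\zeta,\qquad|g|\le N^Ce^{4\eps\sqrt N}.
\]
For $x>a'_+$ and $0\le\tau\le T$ define
\[
w_+(x,\tau)=\frac1{2\pi i}\int\hat F(\zeta)e^{\tau\zeta^2/2-x\zeta}d\zeta,
\]
the integral being taken upward along the two rays $\arg\zeta=\pm\pi/4$. By \eqref{eq:F1}, $w_+$ is real and solves $\partial_\tau w_+=\frac12\partial_x^2w_+$. It is bounded by $N^Ce^{4\eps\sqrt N}$, together with its first two derivatives in $x$. Rotating the contour to the imaginary axis shows that $w_+(x,T)=g(x)$.

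If $x/\tau\ge\rho\sqrt N$, move the contour to the right branch of $\re\zeta^2=(x/\tau)^2$, on which $\re\zeta\ge x/\tau$. Then \eqref{eq:F2} gives
\[
|w_+|+|\partial_xw_+|\le N^Ce^{4\eps\sqrt N}e^{-x^2/(2\tau)}.
\]
In particular $w_+(x,0)=0$. If $x/\tau<\rho\sqrt N$ and $x\le a_+$, then $e^{x^2/(2\tau)}\le e^{\eps\sqrt N}$. Hence
\begin{equation}\label{eq:heat}
|w_+|+|\partial_xw_+|\le e^{6\eps\sqrt N}e^{-x^2/(2\tau)}\qquad(a_+'<x\le a_+,\ 0<\tau\le T).
\end{equation}
Define $w_-$ for $x<-a'_-$ in the same way.

Let $\chi_+$ be a smooth function that rises from $0$ to $1$ within a compact subinterval of $(a_+',a_+)$, and let $\chi_-$ be its analogue on the left. Put $w=\chi_+w_++\chi_-w_-$ and $j=(\partial_\tau-\frac12\partial_x^2)w$. Differentiating $\phi_{(0,1-\tau)}*w(\cdot,\tau)$ in $\tau$ and integrating over $[0,T]$ gives
\[
h\phi=\phi_{(0,1-T)}*\{(1-\chi_+-\chi_-)g\}+\int_0^T\phi_{(0,1-\tau)}*j(\cdot,\tau)\,d\tau=\int\phi_\theta\,d\nu(\theta).
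\]
The signed measure $\nu$ has total mass zero, and its means are confined to a fixed compact subinterval $Y$ of $(-a_-,a_+)$. On the side $v=1-T$ its density is at most $e^{6\eps\sqrt N}$. By \eqref{eq:heat}, its density at $(x,1-\tau)$ with $0<\tau<T$ is at most $Ce^{6\eps\sqrt N}e^{-x^2/(2\tau)}$.

Let $\eta_*$ be the law of $(\mathsf B_\tau,1-\tau)$, where $\tau$ is now the minimum of $T$, the exit time from $(-a_-,a_+)$, and an independent standard exponential time. By \eqref{eq:stop}, $p_{\eta_*}=\phi$. A Brownian bridge from $0$ to $x\in Y$, of duration at most $T$, stays in $(-a_-,a_+)$ with probability bounded below. So for $x\in Y$ the density of $\eta_*$ is at least $ce^{-x^2/(2\tau)}$ at $(x,1-\tau)$, and at least $c$ on the side $v=1-T$. Thus $|\nu|\le Ce^{6\eps\sqrt N}\eta_*$.

Finally let $\pi_0=\eta_0(\{\theta_0\})>0$. If $\|h\|\le e^{-N/2-7\eps\sqrt N}$, then by linearity $|\nu|\le\pi_0\eta_*$ for large $N$. Therefore
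\[
\eta=\eta_0-\pi_0\delta_{\theta_0}+\pi_0\eta_*+\nu
\]
is a distribution on $\Theta$, and $h_\eta=h$. \hfill$\Box$

\end{document}
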